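\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,text={160mm,230mm},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\tM}{\widetilde M}
\newcommand{\hM}{\widehat M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
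\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}

\title[Semi-positive Hermitian manifolds]{Compact Hermitian manifolds with semi-positive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a structure theorem for compact complex manifolds carrying a Hermitian metric with semi-positive Chern bisectional curvature. Neither the metric nor the manifold is assumed to be K\"ahler. A complex Lie group acts locally freely on the universal cover, and its orbit space is a product of a rational homogeneous manifold and weighted projective spaces with positive real weights. In the simply connected case we obtain a complete classification: the manifolds are the C-spaces of Wang and their weighted analogues.
\end{abstract}
\maketitle
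\tableofcontents

\section{Introduction and statements}

\subsection{Semi-positive bisectional curvature}
The prototype of a structure theorem under semi-positive curvature is Mok's solution \cite{Mok} of the generalized Frankel conjecture, which builds on \cite{Mori,SY}. The universal cover of a compact K\"ahler manifold with semi-positive bisectional curvature is biholomorphic to the product of $\C^k$ and a compact Hermitian symmetric space. Zhang and Zhang \cite{ZZ} recently proved structure theorems under much weaker curvature conditions, and characterized rational connectedness by a condition on Hermitian metrics. Their structure theorems, like Mok's, require a K\"ahler metric, because they rest on the de Rham decomposition.

We study Mok's problem for arbitrary compact Hermitian manifolds. A Hermitian metric is called \emph{semi-positive} if its Chern curvature satisfies $R(\xi,\bar\xi,\zeta,\bar\zeta)\geq0$ for all $\xi,\zeta$; this is Griffiths semi-positivity of the tangent bundle. All compact homogeneous complex manifolds and all diagonal Hopf manifolds carry such metrics. The manifold need not contain a rational curve, so the MRC fibration is not available.

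The flat case is due to Boothby \cite{Boo}. Ustinovskiy \cite{U1} found a Hermitian curvature flow that preserves semi-positivity, and deduced that strict positivity at one point characterizes $\PP^n$. In \cite{U2} he showed that, after the flow, the kernel of the Chern--Ricci form is tangent to an action of a complex Lie group on the universal cover. This left open the geometry transverse to the orbits. Uniformization theorems have been obtained for Sasakian manifolds by He and Sun \cite{HS1,HS2} and for Vaisman manifolds by J.~Li \cite{Li}; there the transverse metric is K\"ahler.

\subsection{Structure theorems}
The answer is expressed in terms of the following spaces.

\begin{definition}\label{def-model}
A \emph{model} is a complex manifold
$$C=\widehat Z\times\prod_{i=1}^r\big(\C^{m_i+1}\setminus\{0\}\big),\qquad m_i\geq1,$$
with an action of $\C^N=\C^r\times\C^{N-r}$ of the following kind. The factor $\widehat Z$ is the universal cover of a holomorphic principal $(\C^*)^{N-r}$-bundle over a rational homogeneous manifold $Z$, and $\C^{N-r}$ acts along its fibres. The $i$-th factor of $\C^r$ acts on $\C^{m_i+1}\setminus\{0\}$ by $t\cdot z=(e^{a^i_0t}z_0,\dots,e^{a^i_{m_i}t}z_{m_i})$, with real weights $a^i_j>0$.
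\end{definition}

Thus $C/\C^N=Z\times\PP(a^1)\times\dots\times\PP(a^r)$, where $\PP(a)$ is the weighted projective space with real weights $a$. It is Hausdorff only when the weights are commensurable. Our first main result is the following.

\begin{theorem}\label{main-1}
Let $M$ be a compact connected complex manifold admitting a semi-positive Hermitian metric. Then a simply connected complex Lie group $S$ acts holomorphically and locally freely on the universal cover $\tM$, with orbit space
$$\tM/S=Z\times\PP(a^1)\times\dots\times\PP(a^r).$$
More precisely, there exist
\begin{itemize}
\item[(1)] a model $C$, and a holomorphic principal bundle $\hM\to\tM$ with group $\C^N/\Lambda$, where $\Lambda$ is discrete;
\item[(2)] a lift of the action of $S$ to $\hM$ that commutes with $\C^N$;
\item[(3)] a surjective $\C^N$-equivariant holomorphic submersion $\Phi:\hM\to C$ whose fibres are exactly the orbits of $S$.
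\end{itemize}
The deck group normalizes the action of $S$, and this action is isometric for some semi-positive metric on $M$.
\end{theorem}

The orbits are Chern-flat, being quotients of $S$ with an invariant metric. Every product $Z\times\prod\PP(a^i)$ occurs (Remark \ref{rem-examples}). For simply connected $M$ we determine the manifold itself.

\begin{theorem}\label{main-2}
A compact simply connected complex manifold admits a semi-positive Hermitian metric if and only if it is biholomorphic to $C/V$, where $C$ is a model and $V\subset\C^N$ is a linear subspace acting freely and properly modulo a discrete kernel.
\end{theorem}

For $r=0$ these quotients are the homogeneous C-spaces of Wang \cite{Wang}. Unequal weights give non-homogeneous manifolds, such as the complex structures on products of odd spheres studied in \cite{LN}.

\begin{corollary}\label{main-cor}
Let $M$ be as in Theorem \ref{main-1}.
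\begin{itemize}
\item[(1)] $\pi_1(M)$ is a cocompact lattice in a Lie group with finitely many components.
\item[(2)] If $M$ has nonzero Euler characteristic, or is projective and simply connected, then $M$ is rational homogeneous.
\end{itemize}
\end{corollary}

Part (2) contains the Fano case, which was formulated in \cite[Conjecture 1.3]{U2}. We make no claim about manifolds whose tangent bundle is only nef. When $\pi_1(M)$ is infinite, we do not classify the fibrations $\Phi$ that occur.

Let us outline the proof. Polarizing the inverse of a real-analytic Hermitian metric produces a transitive Lie algebra $\fL$ of local holomorphic vector fields. Its linear isotropy is the holonomy algebra of Ustinovskiy's torsion-twisted connection. Extremal semi-positive $(1,1)$-forms give primitive quotients of $\fL$, and Cartan's classification of primitive Lie algebras then replaces the theorems of de Rham and Berger. Finite-dimensional quotients produce $Z$. Infinite-dimensional quotients split off and carry strictly positive metrics, and an orbifold form of Mori's theorem identifies them.

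\emph{The paper is organized as follows.} Section \ref{sec-basic} introduces $\fL$ and collects the results we quote. Section \ref{sec-null} shows that the space of orbit closures of $S$ is compact. Section \ref{sec-split} proves the splitting theorem, and Section \ref{sec-proof} completes the proofs.

\section{Basic materials}\label{sec-basic}

\subsection*{Notations and conventions}
We write $T$ for the holomorphic tangent bundle, $\nabla$ for the Chern connection of $h$, with $\nabla_i\p_j=\Gamma_{ij}^k\p_k$, and $\Tor$ for its torsion. For $\alpha=h(\cdot,\bar\zeta)\in T^*$ put
$$B(\xi,\alpha)=R(\xi,\bar\xi,\zeta,\bar\zeta),\qquad Q(\alpha)=|\alpha|_h^2 .$$
Let $W$ be a tangent vector to $T^*$ at $\alpha$, with projection $\xi$ and $\nabla$-vertical part $\beta$. The Levi form of $Q$ on $W$ equals $B(\xi,\alpha)+|\beta|^2$. Hence $h$ is semi-positive if and only if $Q$ is plurisubharmonic. A vector field $v$ defines the function $\hat v(\alpha)=\alpha(v)$ on $T^*$.

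The torsion-twisted connection $D$ of \cite{U1} is given by $D_i\p_j=\Gamma^k_{ji}\p_k$ and $D^{0,1}=\bp$. Its curvature has the components
\begin{equation}\label{eq-RD}
R^D(w,\bar w')\xi=R(\xi,\bar w')w,\qquad R^D(w,w')\xi=(\nabla_\xi\Tor)(w,w').
\end{equation}
\emph{Parallel} always refers to $D$; parallel subbundles are holomorphic. We denote by $\fh_x\subset\operatorname{End}(T_x)$ the complex span of the holonomy algebra of $D$.

A tensor is \emph{basic} for a foliation if it is locally pulled back from the local leaf spaces. Orbifolds are effective, and their fundamental groups are taken in the orbifold sense.

\subsection{The Lie algebra of a real-analytic metric}
Suppose that $h$ is real-analytic. On a small coordinate ball $U$, the inverse metric extends to functions $h^{k\bar l}(z,\bar y)$ holomorphic in $(z,\bar y)$. Let $\fL(U)$ be the Lie algebra generated by the holomorphic vector fields
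$$\sigma^l_y=\sum_k h^{k\bar l}(z,\bar y)\frac{\p}{\p z^k},\qquad y\in U,\quad 1\leq l\leq\dim M .$$
For $x\in U$, let $\fL_x$ be its closure in the formal vector fields at $x$. By the identity theorem in $\bar y$, it depends neither on $U$ nor on the coordinates. It is transitive, since the vectors $\sigma_x^l(x)$ span $T_x$.

\begin{lemma}\label{lem-L}
\begin{itemize}
\item[(1)] The local flows of $\fL(U)$ carry the algebras $\fL_x$ to one another.
\item[(2)] A holomorphic tensor or subbundle on $U$ is parallel if and only if it is invariant under $\fL(U)$.
\item[(3)] The linear parts of the elements of $\fL_x$ vanishing at $x$ form exactly $\fh_x$. Moreover $\nabla v(x)\in\fh_x$ for all $v\in\fL_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) follows from the convergent series $(\exp tv)^*w=\sum_k t^k(\ad v)^kw/k!$.

Since $\p_ih^{k\bar l}=-\Gamma^k_{im}h^{m\bar l}$, we have $\nabla\sigma_y^l=0$ at $y$. So the Lie derivative along $\sigma^l_y$ equals $D_{\sigma_y^l}$ at $y$, and invariant objects are parallel. Conversely, the invariance of a parallel object under $\sigma^l_y$ at $z$ is an equation holomorphic in $(z,\bar y)$. It holds for $z=y$, hence identically. This proves (2).

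On the frame bundle, the $D$-horizontal spaces and $\fh$ span an involutive distribution. It is holomorphic, because $\bp$ of the connection form is a curvature term and lies in $\fh$. The lift of $\sigma_y^l$ is horizontal over $y$, so by the argument just used it is everywhere tangent to this distribution. Thus the linear isotropy of $\fL_x$ lies in $\fh_x$. On the other hand, by (1) the lifts of $\fL(U)$ span an involutive distribution of constant rank that contains the horizontal spaces. Its vertical part therefore contains $\fh$. The last assertion follows by subtracting from $v$ a combination of the $\sigma_x^l$.
\end{proof}

By (1), any object canonically attached to $\fL_x$ depends holomorphically on $x$.

\subsection{The Hermitian curvature flow}
\begin{theorem}[Ustinovskiy {\cite[Sections 3--5]{U1}}]\label{thm-U}
Let $h_t$, $0\leq t<\epsilon$, be the Hermitian curvature flow of \cite{U1} starting from a semi-positive metric on a compact manifold. Then $h_t$ is semi-positive. For $t>0$ the set $\{B=0\}\subset T\oplus T^*$ is invariant under parallel transport, and at its points
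$$\p_tR(\xi,\bar\xi,\zeta,\bar\zeta)\geq\tfrac12\big|h\big((\nabla_\xi\Tor)(\cdot,\cdot),\bar\zeta\big)\big|^2+\big|R(\xi,\cdot,\cdot,\bar\zeta)\big|^2 .$$
\end{theorem}

The inequality comes from the evolution equation of $R$ in \cite[Section 3]{U1}: the omitted terms are nonnegative at a zero of $B$, by \cite[Section 4]{U1}. In holomorphic coordinates the flow is a strictly parabolic system with analytic coefficients, so $h_t$ is real-analytic for $t>0$ \cite{Fr}. \emph{From now on $h=h_t$ for a fixed $t\in(0,\epsilon)$.}

\begin{proposition}\label{prop-null}
We have $B(\xi,\alpha)=0$ if and only if $\alpha(\fh_x\xi)=0$. If $W$ is a null vector of the Levi form of $Q$ at $\alpha\in T^*_x$, then $d\hat v(W)=0$ for all $v\in\fL_x$.
\end{proposition}

\begin{proof}
A zero of $B$ is an interior minimum in time, so both squares in Theorem \ref{thm-U} vanish. By \eqref{eq-RD} this says $\alpha(R^D\xi)=0$. Since $\{B=0\}$ is parallel, the Ambrose--Singer theorem gives $\alpha(\fh_x\xi)=0$. The converse follows from $B(\xi,\alpha)=\alpha(R^D(\zeta,\bar\xi)\xi)$.

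A Levi-null vector $W$ has $\beta=0$ and $B(\xi,\alpha)=0$. Hence $d\hat v(W)=\alpha(\nabla_\xi v)=0$ by Lemma \ref{lem-L}(3).
\end{proof}

\subsection{Foliations and primitive Lie algebras}
\begin{theorem}[El Kacimi-Alaoui \cite{EK}]\label{thm-EK}
Consider a transversely K\"ahler foliation of complex codimension $q$ on a compact manifold.
\begin{itemize}
\item[(1)] A basic scalar operator with the symbol of the transverse Laplacian is Fredholm of index zero on basic functions.
\item[(2)] Suppose that the basic cohomology $H_B^{2q}$ is nonzero. Then $H^*_B$ is finite-dimensional and has a Hodge decomposition. Every closed basic real $(1,1)$-form representing $2\pi$ times the basic first Chern class is the Ricci form of a transverse K\"ahler metric.
\end{itemize}
\end{theorem}

A closed transitive Lie algebra of formal vector fields on $\C^m$ is \emph{primitive} if its isotropy subalgebra is maximal.

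\begin{theorem}[Cartan; see \cite{Gu}]\label{thm-Cartan}
Up to a formal change of coordinates, an infinite-dimensional primitive Lie algebra is one of the following:
\begin{itemize}
\item[(a)] the algebra of all vector fields, or of all contact vector fields;
\item[(b)] the algebra of fields preserving a volume form or a symplectic form, either exactly or up to a constant factor.
\end{itemize}
The algebras in \textup{(a)} are simple.
\end{theorem}

\section{The null foliation}\label{sec-null}

Let $\rho$ be the Chern--Ricci form of $h$. By Proposition \ref{prop-null},
$$\cN:=\ker\rho=\{\xi:\fh\xi=0\}$$
is a parallel subbundle. On $\tM$ it is trivialized by the space $\fs$ of parallel vector fields. By Lemma \ref{lem-L}(2), $\fs$ consists of the holomorphic fields commuting with $\fL$. So $\fs$ is a complex Lie algebra, and its elements preserve $h^{-1}=\sum h^{k\bar l}\p_k\otimes\bp_l$.

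These Killing fields are complete. They generate a locally free isometric action of a simply connected complex Lie group $S$, normalized by the deck group $\Gamma$. This is the action found in \cite{U2}.

The form $\rho$ is a transverse K\"ahler form for $\cN$. Let $q$ be the codimension of $\cN$. If $q=0$, then $\tM$ is a single orbit and Theorem \ref{main-1} is trivial, so we assume $q>0$. Unless another foliation is named, \emph{basic} refers to $\cN$.

Let $G$ be the closure of the image of $S$ in the isometry group of $\tM$. It acts properly, and it preserves every continuous basic tensor.

\begin{proposition}\label{prop-compact}
The foliation $\cN$ has a transverse K\"ahler metric with positive Ricci curvature, and $\tM/G$ is compact.
\end{proposition}

\begin{proof}
Let $v_1,\dots,v_k$ be a basis of $\fs$, with Gram matrix $g_{a\bar b}$, and put $u=\log\det(g_{a\bar b})$. Deck transformations change $u$ by constants, so $du$ descends to $M$.

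\emph{Step 1: $u$ is basic.} Write $[v_a,v_b]=c_{ab}^dv_d$. Invariance of $h$ gives $v_eg_{a\bar b}=c^d_{ea}g_{d\bar b}$. Hence $v_eu=\tr\ad v_e$ is constant, and $\sum_av_ag^{a\bar b}=g^{e\bar b}v_eu$. The field $Y=g^{a\bar b}(\bar v_bu)v_a$ descends to $M$. As the $v_a$ are divergence-free, $\operatorname{div}Y=|Y|^2$. Integration over $M$ gives $Y=0$.

\emph{Step 2: $u$ descends to $M$.} Let $h^T$ be the quotient metric on $T/\cN$, written in transverse coordinates $z$, and put $\psi=u+\log\det h^T$. Locally $dV_h$ is $e^\psi$ times the product of Lebesgue measure in $z$ and the leafwise measure dual to $v_1,\dots,v_k$. Thus $\rho=-\ddb\psi$.

Let $Y=Y^i\p_i$ be a basic transverse field on $M$. Its lift orthogonal to $\cN$ commutes with $\fs$, so the vertical part of the lift preserves the leafwise measure. The divergence theorem gives
\begin{equation}\label{eq-Stokes}
\int_Me^{-\psi}\p_i(e^\psi Y^i)\,dV_h=0 .
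\end{equation}
So we may integrate basic tensors by parts exactly as on a K\"ahler manifold with K\"ahler form $\rho$ and volume density $e^\psi$. The weighted Ricci form is $-\ddb\psi=\rho$. The Bochner--Kodaira identity for basic $(0,1)$-forms therefore reads
$$\|\bp\beta\|^2+\|\bp^*\beta\|^2=\|\nabla^{0,1}\beta\|^2+\|\beta\|^2 ,$$
where the norms and the connection are those of $\rho$.

The operator $\bp^*\bp$ on basic functions kills only the constants. By Theorem \ref{thm-EK}(1) and \eqref{eq-Stokes}, its range consists of the functions of mean zero. So $\bp^*\bp\phi=\bp^*(\bp u)$ for some complex basic function $\phi$ on $M$. The identity gives $\bp(u-\phi)=0$. Then $\operatorname{Im}\phi$ is pluriharmonic on $M$, hence constant, and so $u-\phi$ is constant.

\emph{Step 3.} Now $\rho$ differs from the Ricci form of $h^T$ by $\ddb$ of a basic function on $M$. Apply \eqref{eq-Stokes} to $e^{-u}Y$. It shows that integration against $e^{-u}dV_h$ kills the densities of exact basic $2q$-forms, so $[\rho^q]\neq0$ in $H^{2q}_B$. Theorem \ref{thm-EK}(2) yields a transverse K\"ahler metric with Ricci form $\rho$.

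Extend it to a bundle-like metric on $M$ and lift to $\tM$. By Hebda's transverse Myers theorem \cite{He}, the leaf space of $\tM$ has finite diameter. Hence $\tM/G$ is compact.
\end{proof}

Next we replace $\tM$ by a compact manifold with the same leaf space, in the spirit of Haefliger and Salem \cite{HaS}. Let $K\subset G$ be a maximal compact subgroup. By Abels' theorem \cite{Ab}, $\tM=G\times_KO$ for a $K$-invariant closed submanifold $O$. It is compact by Proposition \ref{prop-compact}, and simply connected because $G/K$ is contractible.

The image of $S$ is dense in $G$, so $\fs$ contains the derived algebra of $G$. The quotient of the universal cover of $G$ by $S$ is thus a vector group, in which $\pi_1(G)=\pi_1(K)$ has dense image. It follows that $G=SK$.

Let $K_0\subset S$ be the preimage of $K$. Then $S/K_0=G/K$, so $K_0$ is connected and simply connected, and
\begin{equation}\label{eq-slice}
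\tM=S\times_{K_0}O,\qquad K_0=K'\times\fa .
\end{equation}
Here $K'$ is compact semisimple, and $\fa$ is a real vector group whose image is central in $K$.

Basic forms on $\tM$ correspond to basic forms for the $K_0$-orbits on $O$. From now on $H^*_B$ denotes their real cohomology. Let $\nu$ be the determinant of a $K$-invariant connection form for the $K_0$-action, and put $\int\gamma:=\int_O\gamma\wedge\nu$ for basic $2q$-forms. Since $K_0$ is unimodular, $\int$ kills exact basic forms. So Theorem \ref{thm-EK}(2) applies on $O$.

A basic holomorphic $p$-form with $p>0$ vanishes, by the Bochner formula at a maximum of its norm for the metric of Proposition \ref{prop-compact}. Therefore
\begin{equation}\label{eq-vanish}
H_B^{p,0}=H_B^{0,p}=0\qquad(p>0),
\end{equation}
and every class in $H_B^2$ has type $(1,1)$.

\section{Splitting theorem}\label{sec-split}

Throughout this section we work on $\tM$. The goal is the following statement.

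\begin{theorem}\label{thm-split}
There are parallel foliations $\cB_1,\dots,\cB_N$ containing $\cN$, $\cB_i$-basic Hermitian metrics $h_i$ on $T/\cB_i$, and an integer $0\leq r\leq N$, with the following properties.
\begin{itemize}
\item[(1)] The Ricci form $\omega_i$ of $h_i$ is positive on $T/\cB_i$, and the classes $[\omega_i]$ form a basis of $H^2_B$.
\item[(2)] For $i\leq r$, the metric $h_i$ has strictly positive bisectional curvature.
\item[(3)] There is a basic holomorphic submersion $\tau$ of $\tM$ onto a rational homogeneous manifold $Z$. For $i>r$, the Hermitian line bundle $\det(T/\cB_i)$ is pulled back from $Z$.
\item[(4)] The natural map $T/\cN\to\tau^*T_Z\oplus\bigoplus_{i\leq r}T/\cB_i$ is an isomorphism.
\end{itemize}
\end{theorem}

\subsection{Harmonic forms}
We call a closed basic real $(1,1)$-form $\eta$ \emph{harmonic} if $\tr_h\eta$ is constant. In the K\"ahler case such forms are parallel (compare \cite{WYZ}). Here only their kernels are.

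\begin{lemma}\label{lem-harmonic}
\begin{itemize}
\item[(1)] The kernel of a semi-positive harmonic form is a parallel foliation.
\item[(2)] Every closed basic real $(1,1)$-form $\eta_0$ is cohomologous to a harmonic form, which can be taken semi-positive if $\eta_0$ is.
\end{itemize}
\end{lemma}

\begin{proof}
Differentiate $h^{k\bar l}\eta_{k\bar l}$ twice, using $\p_i\eta_{k\bar l}=\p_k\eta_{i\bar l}$ and $\p_ih^{k\bar l}=-\Gamma^k_{im}h^{m\bar l}$. This gives
\begin{equation}\label{eq-Weitz}
\p_i\bp_j\tr_h\eta=h^{m\bar l}D_{\bar l}D_m\eta_{i\bar j}+R_{i\bar j}{}^{k\bar l}\eta_{k\bar l}+A_i^k\eta_{k\bar j},\qquad A^k_i=h^{m\bar l}\bp_l\Gamma^k_{im}.
\end{equation}
If $\eta=\sqrt{-1}\sum\alpha_a\wedge\bar\alpha_a$ at a point, the curvature term on $(\xi,\bar\xi)$ equals $\sum_aB(\xi,\alpha_a)\geq0$.

(1) Put $F(\xi)=\eta(\xi,\bar\xi)\geq0$ on the total space of $T$. The real part of \eqref{eq-Weitz} says locally that $(\sum X_a^2+X_0)F\leq0$. Here the $X_a$ span the $D$-horizontal distribution, and $X_0$ absorbs the term with $A$. By Bony's maximum principle \cite{Bony}, used as in \cite{BS}, the zero set of $F$ is invariant under the flows of the $X_a$. So $\ker\eta$ is parallel. It is integrable because $\eta$ is closed.

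(2) Basic functions are the $K$-invariant functions on $O$. On them, $\tr_h\ddb$ is the restriction of a $K$-invariant elliptic operator on $O$ with no term of order zero: take the Laplacian of an invariant bundle-like metric and correct it by an invariant vector field. Hence, for a suitable constant $c$, the solution of
$$\p_t\phi=\tr_h(\eta_0+\ddb\phi)-c,\qquad \phi|_{t=0}=0,$$
converges smoothly as $t\to\infty$. The forms $\eta_t=\eta_0+\ddb\phi$ satisfy $\p_t\eta_t=\ddb\tr_h\eta_t$ and converge to a harmonic form.

If $\eta\geq0$, the last two terms of \eqref{eq-Weitz} are nonnegative on null vectors of $\eta$. As $\tM/G$ is compact, Hamilton's maximum principle for tensors \cite{Ham} shows that $\eta_t$ stays semi-positive.
\end{proof}

We call a semi-positive harmonic form $\eta\neq0$ \emph{extremal} if every harmonic form whose kernel contains $\ker\eta$ is a multiple of $\eta$.

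\begin{lemma}\label{lem-basis}
There are extremal forms $\eta_1,\dots,\eta_N$ whose classes form a basis of $H_B^2$. Their kernels $\cB_i$ are distinct, and $\bigcap\cB_i=\cN$.
\end{lemma}

\begin{proof}
Suppose that $\eta\geq0$ is harmonic, nonzero and not extremal. Choose a trace-free harmonic $\eta'\neq0$ whose kernel contains $\ker\eta$. Then $\eta+t\eta'\geq0$ exactly on a compact interval with $0$ in its interior. At each endpoint the rank drops somewhere, hence everywhere by Lemma \ref{lem-harmonic}(1). By induction on the rank, $\eta$ is a sum of extremal forms.

A semi-positive harmonic representative $\eta_\rho$ of $[\rho]$ has constant rank, and $\int\eta_\rho^q>0$. So it is positive on $T/\cN$. Any harmonic form becomes semi-positive after adding a multiple of $\eta_\rho$. By \eqref{eq-vanish}, extremal forms thus span $H^2_B$, and we select a basis.

The kernels are distinct by extremality. A combination of the $\eta_i$ represents $[\rho]$ and so has nonzero $q$-th power. Hence the parallel bundle $\bigcap\cB_i$ equals $\cN$.
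\end{proof}

\begin{lemma}\label{lem-extremal}
Let $\eta$ be extremal, with kernel $\cB$.
\begin{itemize}
\item[(1)] The quotient metric on $T/\cB$ is $\cB$-basic, and its Ricci form is cohomologous to a positive multiple of $\eta$.
\item[(2)] There is no parallel foliation $\cB'$ with $\cB\subsetneq\cB'\subsetneq T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m$ be the codimension of $\cB$. Along a plaque of $\cB$, write $\eta=\sqrt{-1}\sum_{a\leq m}\alpha_a\wedge\bar\alpha_a$ with $\cB$-basic holomorphic $1$-forms $\alpha_a$. The function $\sum|\alpha_a|^2=\tr_h\eta$ is constant. Semi-positivity forces $\nabla\alpha_a=0$ along the plaque, so the quotient metric is $\cB$-basic.

Now let $\cB'\supset\cB$ be a parallel foliation of codimension $m'>0$. The Ricci form $\rho'$ of $T/\cB'$ is semi-positive and $\cB$-basic. Let $\eta'\geq0$ be a harmonic representative of $[\rho']$. If $m<q$, then
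$$\int\eta'\wedge\eta^m\wedge\rho^{q-m-1}=\int\rho'\wedge\eta^m\wedge\rho^{q-m-1}=0 ,$$
so $\ker\eta'\supset\cB$. This inclusion is trivial if $m=q$. Thus $\eta'=\lambda\eta$ with $\lambda\geq0$.

If $\lambda=0$, then $\rho'$ is exact and semi-positive, hence zero. A flat section of $\det(T/\cB')^*$ is then a nonzero basic holomorphic $m'$-form, contradicting \eqref{eq-vanish}. So $\lambda>0$. Taking $\cB'=\cB$ proves (1).

Finally we use Bott's vanishing argument. Modify the Chern connection of $\det(T/\cB')$ so that it equals the Bott connection along $\cB'$ and is unchanged on the orthogonal complement. The correction is a basic $(1,0)$-form. The new curvature lies in the ideal generated by the conormal bundle of $\cB'$, so $[\rho']^{m'+1}=0$ in basic cohomology. Since $\int\eta^j\wedge\rho^{q-j}>0$ for $j\leq m$, we get $m'=m$.
\end{proof}

\subsection{Primitive quotients}
Fix $x\in\tM$. By Lemma \ref{lem-L}(2), $\fL_x$ projects to the formal vector fields on the local leaf space of $\cB_i$. Its image $\fL_i$ is closed, since continuous linear maps between linearly compact spaces have closed image.

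\begin{lemma}\label{lem-primitive}
The algebra $\fL_i$ is primitive. If it is infinite-dimensional, then it is of type \textup{(a)} in Theorem \ref{thm-Cartan}, and $T/\cB_i$ has a $\cB_i$-basic metric with strictly positive bisectional curvature.
\end{lemma}

\begin{proof}
Suppose that a subalgebra lies strictly between $\fL_i$ and its isotropy. The values at $x$ of its preimage in $\fL_x$ form an $\fh_x$-invariant subspace strictly between $\cB_{i,x}$ and $T_x$. Extend it to a parallel subbundle $\cB'$. The Frobenius tensor of $\cB'$ is $\fL$-invariant, hence parallel. It vanishes at $x$, because there it is computed by brackets in the subalgebra. So $\cB'$ is a foliation, contradicting Lemma \ref{lem-extremal}(2).

In case (b), $\fL_i$ preserves a line of formal volume forms. The line is unique, since the derived algebra of $\fL_i$ is transitive. The $1$-jets of these lines define a $\cB_i$-basic holomorphic connection on $\det(T/\cB_i)$. The Ricci form $\rho'$ of $T/\cB_i$ is then $\bp$ of a basic $(1,0)$-form. Thus $\int\rho'\wedge\rho^{q-1}=0$, contradicting Lemma \ref{lem-extremal}(1).

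In case (a), let $Q_i$ be the squared norm on the cotangent bundle of a local leaf space. Its pull-back is the restriction of $Q$ to the conormal bundle of $\cB_i$. So $Q_i$ is plurisubharmonic. By Proposition \ref{prop-null}, a Levi-null vector $W$ of $Q_i$ at $\alpha\neq0$ is killed by $d\hat v$ for every $v\in\fL_i$. If $\fL_i$ consists of all vector fields, this forces $W=0$, and the quotient metric is strictly positive.

Suppose that $\fL_i$ is the contact algebra, with contact distribution $\cD$, and let $W\neq0$. By transitivity, the projection $\xi$ of $W$ is nonzero. The image of $\xi$ under the linear isotropy contains $\cD$, and it is killed by $\alpha$. So $\alpha$ lies in the conormal line bundle $\cD^\perp$.

The restrictions of the $\hat v$ to $\cD^\perp$ are all the fibrewise linear functions. Hence $W$ is not tangent to $\cD^\perp$. Put $Q'(\alpha)=\big|\alpha|_{\cD}\big|^2$. This function vanishes on $\cD^\perp$ and is nondegenerate in the normal directions, so its Levi form is positive on $W$.

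Since $\tM/G$ is compact, $Q_i+\epsilon Q'$ is strictly plurisubharmonic off the zero section for small $\epsilon>0$. It defines the required metric.
\end{proof}

\begin{lemma}\label{lem-finite}
If $\fL_i$ is finite-dimensional, then it is simple. There is then a holomorphic submersion $\tau_i$ of $\tM$ onto a rational homogeneous manifold $Z_i$, with $\ker d\tau_i=\cB_i$.
\end{lemma}

\begin{proof}
The projections of the algebras $\fL(U)$ form a local system. As $\tM$ is simply connected, we obtain a transitive Lie algebra $\fg_i\cong\fL_i$ of global $\cB_i$-basic sections of $T/\cB_i$.

Its isotropy subalgebra is maximal, so it is either self-normalizing or an ideal. An ideal would be zero, which gives $\dim\fg_i=1$ and a nonzero basic holomorphic $1$-form. This contradicts \eqref{eq-vanish}.

Let $\tau_i$ send each point to its isotropy subalgebra, viewed in a Grassmannian of $\fg_i$. This is a submersion to an orbit $Z_i$ of the adjoint group, with kernel $\cB_i$. Its image is open, and it is compact because $\tau_i$ is $G$-invariant. So $\tau_i$ is onto and $Z_i$ is projective.

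By Borel's fixed point theorem, the isotropy contains a Borel subalgebra, and hence the radical. As $\fg_i$ acts effectively, it is semisimple with maximal parabolic isotropy. It is therefore simple.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-split}]
Order the indices so that $\fL_i$ is infinite-dimensional exactly for $i\leq r$. For these indices take $h_i$ from Lemma \ref{lem-primitive}. For $i>r$, pull back a K\"ahler--Einstein metric from $Z_i$. Lemmas \ref{lem-basis} and \ref{lem-extremal} give (1), and (2) is clear.

Put $\tau=(\tau_i)_{i>r}$, and let $\fg$ be the image of $\fL_x$ in $\prod_{i>r}\fL_i$. As in Lemma \ref{lem-finite}, $\tau$ is a submersion onto a compact orbit $Z\subset\prod Z_i$ of the group generated by $\fg$. Such an orbit is rational homogeneous, which gives (3).

The map in (4) is injective because $\bigcap\cB_i=\cN$. For surjectivity, let $I_i$ be the kernel of $\fL_x\to\fL_i$. All the $\fL_i$ are simple and non-abelian. By the Chinese remainder theorem, $\fL_x$ maps onto the product of its quotients by the distinct ideals among the $I_i$.

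We claim that $I_i\neq I_j$ when $i\leq r$ and $j\neq i$. Otherwise the isotropy of $\fL_j$ is a proper open subalgebra of $\fL_i$. It is maximal, and it differs from the isotropy of $\fL_i$ because $\cB_j\neq\cB_i$. So it contains a field $v$ not vanishing at the origin.

Now $\fL_i$ is the space of formal sections of a natural vector bundle, namely the tangent bundle or the quotient by the contact distribution. In suitable coordinates and frames, $\ad v$ acts as $\p/\p z^1$. An open subalgebra contains $(z^1)^n\fL_i$ for large $n$, and $(\ad v)^n$ maps this space onto $\fL_i$. This contradicts properness.

Hence $\fL_x$ maps onto $\fg\times\prod_{i\leq r}\fL_i$, and (4) follows by transitivity.
\end{proof}

\section{Structure theorems}\label{sec-proof}

\subsection{Strictly positive factors}
We need an orbifold form of Mori's theorem. Bend-and-break on orbifolds goes back to Chen and Tseng \cite{CT}. The use of curves with one orbifold point to characterize weighted projective spaces is due to Li and Zhou \cite{LZ}. We do not claim the next statement as new, and include a proof for completeness.

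\begin{proposition}\label{prop-Mori}
Let $\cY$ be a compact simply connected complex orbifold of dimension $m$, with a Hermitian metric of strictly positive bisectional curvature. Then $\cY$ is a weighted projective space.
\end{proposition}

\begin{proof}
For $m=1$ this is the classification of compact orbifold surfaces, so let $m\geq2$. The bundle $-K_{\cY}$ is ample, and $\cY$ is algebraic. We use the proper moduli spaces of twisted stable maps \cite{AV}, and bend-and-break as in \cite[II.5]{Kol}.

Let $\PP(1,\ell)$ have coordinates $(\zeta_0,\zeta_1)$ of weights $(1,\ell)$, and put $\infty=\{\zeta_0=0\}$. A \emph{teardrop} is a nonconstant representable map $f:\PP(1,\ell)\to\cY$. Its degree is $\deg f^*T_{\cY}$. Let $w_1,\dots,w_m\in\{1,\dots,\ell\}$ be the weights of $\mu_\ell$ on the tangent space at $f(\infty)$. Let $E$ be the direct image on $\PP^1$ of $f^*T_{\cY}(-\infty)$. Then $\deg f^*T_{\cY}=\deg E+\sum w_j/\ell$.

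\emph{Step 1: a teardrop of minimal degree has $\deg E\leq1$.} Fix a second point whose image differs from that of $\infty$. The deformations of $f$ that fix both points have dimension at least $\chi(E(-1))=\deg E$. If $\deg E\geq2$, bend-and-break gives a limit with two or more nonconstant components. After the second point is forgotten, an end component not containing $\infty$ is a teardrop of smaller degree. This argument also works in large positive characteristic.

\emph{Step 2: teardrops exist.} Take a nonconstant map to $\cY$ from a smooth curve of positive genus, and reduce modulo a large prime. After composition with a power of Frobenius, the map deforms with one point fixed. By the rigidity lemma, some limit has a rational tail, and an end component of the tail is a teardrop. By Step 1 there is a teardrop of degree at most $m+1$. These form a bounded family, so one exists in characteristic zero.

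\emph{Step 3: the minimal family.} Fix a teardrop of minimal degree, and put $x=f(\infty)$. Let $\cH$ be the connected space of its deformations with framed restriction to $\infty$. Vector bundles on $\PP(1,\ell)$ split \cite{MT}, and the summands of $f^*T_{\cY}$ have positive degree. So $E$ is globally generated for every member of $\cH$. Hence $\cH$ is a manifold with tangent space $H^0(E)$.

The group $\C^*\ltimes\C$ acts on $\cH$ by $(\zeta_0,\zeta_1)\mapsto(s\zeta_0,\zeta_1+b\zeta_0^\ell)$. The action is proper, and the quotient is compact, because a reducible limit would contain a teardrop of smaller degree. The subgroup $\C$ acts freely.

In a chart at $x$ that diagonalizes $\mu_\ell$, write $f_j(\zeta_0,1)=c_j(f)\zeta_0^{w_j}+\cdots$. The differential of $c:\cH\to\C^m$ is the evaluation $H^0(E)\to E_\infty$. It is surjective, with kernel of dimension $\deg E\leq1$. Moreover $c$ is $\C$-invariant and has weights $w_j$ under $\C^*$. So $\deg E=1$. Also $c$ never vanishes, since otherwise a fibre would contain a two-dimensional orbit.

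Thus $\cH/\C\to\C^m\setminus\{0\}$ is a proper local biholomorphism, hence an isomorphism. The equivariant $\C$-bundle $\cH\to\C^m\setminus\{0\}$ is trivial, because $H^1(\PP(w),\cO(\ell))=0$. We obtain $\cH=(\C^m\setminus\{0\})\times\C$, on which $\C^*$ acts with weights $(w,\ell)$.

\emph{Step 4.} The evaluation $f\mapsto f(1,0)$ is a $\C^*$-invariant submersion $\cH\to\cY$. It induces a local isomorphism
$$\PP(w,\ell)\setminus\{p\}\longrightarrow\cY,\qquad p=(0:\dots:0:1).$$
This map tends to $x$ at $p$, since $f(1,b)\to x$ as $b\to\infty$, locally uniformly in $f$. A punctured ball in $\C^m$ is simply connected, so the map lifts to charts and extends across $p$. Its Jacobian cannot vanish at $p$ alone. Hence $\PP(w,\ell)\to\cY$ is a covering, and so an isomorphism.
\end{proof}

To pass to real weights we perturb the Reeb field, a standard device in Sasakian geometry.

\begin{corollary}\label{cor-Sasaki}
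Let $\Sigma$ be a compact simply connected Sasakian orbifold of dimension $2m+1\geq3$. Suppose that its Reeb foliation has a basic Hermitian metric of strictly positive bisectional curvature. Then its complex cone $\Sigma\times\R$ is $\C^{m+1}\setminus\{0\}$, and the complexified Reeb flow is diagonal with positive real weights.
\end{corollary}

\begin{proof}
The closure of the Reeb flow is a torus $\mathbb T$. It preserves the CR structure and the given metric on the contact distribution. Let $\xi'\in\operatorname{Lie}\mathbb T$ be close to the Reeb field and generate a circle.

The quotient $\cY$ of $\Sigma$ by this circle is a simply connected complex orbifold, and the metric descends to it. In transverse charts the descended metric depends smoothly on $\xi'$, so its curvature is still strictly positive. By Proposition \ref{prop-Mori}, $\cY$ is a weighted projective space.

The cone is the complement of the zero section in a negative line bundle $\cO(-k)$ over $\cY$. Simple connectedness gives $k=1$, so the cone is $\C^{m+1}\setminus\{0\}$. The torus $\mathbb T$ acts on the graded polynomial ring $\bigoplus_jH^0(\cO(j))$, and we choose eigenvectors as generators. This diagonalizes the Reeb flow. The weights are positive because the radial flow contracts every point to the vertex.
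\end{proof}

\subsection{Proof of Theorem \ref{main-1}}
Put $L_i=\det(T/\cB_i)^*$. Let $\hM$ be the universal cover of the $(\C^*)^N$-bundle over $\tM$ formed by the nonzero vectors of the $L_i$. It is a principal $\C^N/\Lambda$-bundle, and the action of $S$ lifts to it.

Let $P\to O$ be the product of the unit circle bundles of the $L_i$, with universal cover $\widetilde P$. Its connection forms $\theta_i$ satisfy $d\theta_i=\omega_i$. They are basic for the $K_0$-orbits. By \eqref{eq-slice},
$$\hM=S\times_{K_0}(\widetilde P\times\R^N).$$

\emph{Step 1: $K_0$ acts properly on $\widetilde P$.} Let $\vartheta$ be a $K$-invariant $\fa$-valued $1$-form on $O$ that restricts on the orbits to the projection $\operatorname{Lie}K_0\to\fa$. Then $d\vartheta$ is basic. By Theorem \ref{thm-split}(1), $d\vartheta=\sum c_i\omega_i+d\beta$ with $c_i\in\fa$ and $\beta$ basic.

So $\vartheta-\beta-\sum c_i\theta_i$ is closed on $P$. On $\widetilde P$ it equals $dF$, where $F(ka\cdot p)=F(p)+a$ for $k\in K'$ and $a\in\fa$. As $K'$ is compact, the action is proper. It is also locally free, so $O'=\widetilde P/K_0$ is a simply connected orbifold.

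\emph{Step 2: $O'$ is a product.} Give $O'$ the complete metric obtained by adding a K\"ahler metric from $Z$, the K\"ahler metrics $\omega_i$ for $i\leq r$, and all the $\theta_i^2$. By Theorem \ref{thm-split}(3) and (4), it is locally a Riemannian product. One factor is the torus bundle $P_Z\to Z$ of the $L_i$ with $i>r$. The others are the Sasakian circle bundles of the $L_i$ over local leaf spaces of $\cB_i$, for $i\leq r$.

The de Rham theorem for complete simply connected orbifolds \cite[Section 2]{KL} gives
$$O'=\Sigma_0\times\Sigma_1\times\dots\times\Sigma_r .$$
The natural map $\Sigma_0\to P_Z$ is a local isometry, so $\Sigma_0$ is the universal cover of $P_Z$. For $i\geq1$, $\Sigma_i$ is a simply connected Sasakian orbifold carrying the transverse metric $h_i$.

\emph{Step 3: $\Sigma_i$ is compact for $i\geq1$.} The fibre group $\R^N$ acts cocompactly on $\widetilde P$, and only its $i$-th factor acts nontrivially on $\Sigma_i$. So the Reeb flow of $\Sigma_i$ is cocompact.

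A one-parameter group of isometries either acts properly or has compact closure. In the first case $\Sigma_i$ would be a principal $\R$-bundle over a compact K\"ahler orbifold. This bundle is trivial, so the K\"ahler form $\omega_i$ would be exact, which is impossible. Hence the flow has compact closure, and $\Sigma_i$ is compact.

\emph{Step 4.} The orbit space $\hM/S=O'\times\R^N$ is holomorphically the product of $\widehat Z=\Sigma_0\times\R^{N-r}$ and the cones over $\Sigma_1,\dots,\Sigma_r$. By Corollary \ref{cor-Sasaki} it is a model $C$. In particular it has no orbifold points, so the quotient map $\Phi:\hM\to C$ is a submersion. It is $\C^N$-equivariant by construction. \qed

\subsection{Simply connected manifolds and applications}

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
Let $M$ be compact, simply connected and semi-positive. The adjoint representation of $S$ is holomorphic and bounded, so $S=\fs$ is a vector group.

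Let $\vartheta$ be the orthogonal projection $T\to\cN=M\times\fs$, regarded as an $\fs$-valued $(1,0)$-form. As before, $d\vartheta=\sum c_i\omega_i+d\beta$ with $c_i\in\fs$ and $\beta$ basic. The $(0,1)$-part of $\beta$ is $\bp$-closed. By \eqref{eq-vanish} we may therefore take $\beta$ of type $(1,0)$.

Let $\theta_i'$ be the Chern connection forms on $\hM$, of type $(1,0)$ and normalized by $d\theta_i'=\omega_i$. Then $\vartheta-\beta-\sum c_i\theta_i'=dF$ for a holomorphic map $F:\hM\to\fs$. It satisfies
$$F(s\cdot p)=F(p)+s,\qquad F(t\cdot p)=F(p)+\lambda(t)\qquad(s\in\fs,\ t\in\C^N),$$
where $\lambda:\C^N\to\fs$ is linear. Hence $(\Phi,F):\hM\to C\times\fs$ is an isomorphism.

Modulo the image of $\lambda$, the map $F$ descends to the compact manifold $M$ and so is constant. Thus $\lambda$ is onto. With $V=\ker\lambda$, the map $C=F^{-1}(0)\to M$ is a principal $V/\Lambda$-bundle.

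For the converse, it suffices to find a $\C^N$-invariant semi-positive metric on a model, since quotient metrics are semi-positive. The manifold $\widehat Z$ is homogeneous under a complex Lie group that centralizes $\C^{N-r}$. A constant Hermitian metric on its Lie algebra induces the required metric on $\widehat Z$.

On $\C^{m+1}\setminus\{0\}$, define $\varrho>0$ by $\sum|z_j|^2\varrho^{-2a_j}=1$. The domain
$$\{(z,w):\log\varrho(z)<\operatorname{Re}w\}=\Big\{\sum|z_je^{-a_jw}|^2<1\Big\}$$
is biholomorphic to the product of a ball and $\C$. So $\log\varrho$ is plurisubharmonic. Hence $Q=\sum\varrho^{2a_j}|\alpha_j|^2$ is plurisubharmonic, and it is invariant under the weighted action.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{main-cor}]
(1) Let $G'$ be the closure of $\Gamma G$ in the isometry group of $\tM$. It acts properly, and its normal subgroup $G$ acts cocompactly. So $G'/G$ is compact, and $G'$ has finitely many components. The subgroup $\Gamma$ is discrete and cocompact in $G'$.

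(2) The bundle $\cN$ is flat, so $\cN\neq0$ forces the Euler characteristic to vanish. On a simply connected projective manifold, every holomorphic vector field has a zero by Borel's fixed point theorem. In both cases $S$ is trivial, and $\hM=C$.

As $\C^N/\Lambda$ acts freely on $C$, the weights within each factor are equal. Hence $\tM=Z\times\prod\PP^{m_i}$ is rational homogeneous. Each of its automorphisms has a fixed point, so $M=\tM$.
\end{proof}

\begin{remark}\label{rem-examples}
The metric built from $\varrho$ descends to the Hopf manifold obtained by dividing $\C^{m+1}\setminus\{0\}$ by the action of $\mathbb Z\subset\C$. The kernel of its Chern--Ricci form is tangent to the $\C$-orbits, whose orbit space is $\PP(a)$. Taking products with $Z$ realizes every orbit space in Theorem \ref{main-1}.

Weights are needed even when $M$ is simply connected. Let $M\cong S^3\times S^3$ be the quotient of $(\C^2\setminus\{0\})^2$ by $t\cdot(z,w)=(e^tz_1,e^{2t}z_2,e^{\sqrt{-1}t}w)$. It is semi-positive by Theorem \ref{main-2}. The map $([z_1^2:z_2],[w]):M\to\PP^1\times\PP^1$ has connected fibres and critical locus $\{z_1=0\}$. By Blanchard's lemma, $\operatorname{Aut}^0(M)$ preserves this locus, so $M$ is not homogeneous.
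\end{remark}

\end{document}
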